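\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\n}[2]{\| #1 \|_{#2}}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{satz}{Theorem}

\begin{document}

\title{A resonant amplifier for Airy waves with application to
nonuniqueness for gKdV-3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Cauchy problem
\[u_t+u_{xxx}+(u^4)_x=0,\hspace{1cm}u(0)=u_0\in\dot B^{-1/6}_{2,\infty}(\R)\]
is known to be globally wellposed for small data in this scale invariant
space. We prove that uniqueness fails for large data. There is an open set
of real data, each of which has a two-parameter family of solutions on
$[0,\infty)$. All of them belong to the class in which small data have exactly
one solution. As a consequence, for every $s<-\frac16$ uniqueness fails for a
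dense set of data in $H^s(\R)$. The proof rests on a self-similar chain of
five-wave resonances, which amplifies a signal on its way down from infinite
frequency.
\end{abstract}

This note deals with the uniqueness of real valued solutions of
\begin{equation}\label{eq}
u_t+u_{xxx}+(u^4)_x=0,\hspace{1cm}u(0)=u_0,\hspace{1cm}x\in\R,
\end{equation}
the generalized Korteweg-de Vries equation of order three (gKdV-3), at the
regularity determined by the scaling $u\mapsto\lambda^{2/3}u(\lambda^3t,\lambda x)$.
Kenig, Ponce and Vega \cite{KPV93} obtained local wellposedness in $H^s$ for
$s\ge\frac1{12}$. Gr\"unrock \cite{G05} covered the whole subcritical range
$s>-\frac16$ and pointed to scaling as evidence that $-\frac16$ is the limit.
Tao \cite{T07} reached $\dot H^{-1/6}$. Koch and Marzuola \cite{KM12} solved
(\ref{eq}) globally for small data in the larger critical space
$B=\dot B^{-1/6}_{2,\infty}$, with norm
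\[\n{f}{B}=\sup_{\mu\in2^{\mathbb Z}}\mu^{-1/6}\n{f_\mu}{L^2},\]
where $f_\mu$ are the Littlewood-Paley pieces of $f$. We have
$\dot H^{-1/6}\subset B\subset H^s$ for all $s<-\frac16$.

Here we show that this theory cannot be extended to large data in $B$, nor to
any $H^s$ with $s<-\frac16$. \emph{For all $u_0$ in a nonempty open subset of
$B$, problem (\ref{eq}) has a continuum of solutions, each of which is a small
perturbation of $e^{-t\partial^3}u_0$ in the critical solution space.} The
precise statements are Theorem 1 and Corollary 1 below.

Earlier negative results are of a different nature. In \cite{BKPSV} solitary
waves are used to disprove uniform continuity of gKdV flows at the scaling
index. Nonunique weak solutions of periodic dispersive equations were
constructed by Christ \cite{C05} and, for periodic gKdV by convex integration,
by Gismondi, Ma, Pathak and Radu \cite{GMPR}. The closest analogue of our
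theorem is the nonuniqueness for the Navier-Stokes equations with large
critical data, due to Coiculescu and Palasek \cite{CP25}. The idea of deriving
nonuniqueness from an unstable self-similar solution goes back to Jia and
\v{S}ver\'ak \cite{JS15} and to Vishik \cite{V18}. The instability used here
is a five-wave version of the parametric amplification known from nonlinear
optics.

We work with the spaces $U^2\subset V^2$ of Koch and Tataru, adapted to the
Airy group, see \cite{HHK}. Spaces of this type were applied to (\ref{eq}) in
\cite{KM12}. Functions given for $t\ge0$ are extended by zero, and
\[\n{u}{X}=\sup_\mu\mu^{-1/6}\n{u_\mu}{U^2},\qquad
\n{u}{Y}=\sup_{\mu,\ 0<t\le\infty}
\frac{\n{1_{[0,t)}u_\mu}{U^2}}{\mu^{1/6}\,\omega(t\mu^3)},\]
where $\omega(z)=\min(1,z)^{1/12}$. Both norms are invariant under dyadic
rescaling, and $Y\subset X$. Put
\[\D F(t)=\int_0^te^{-(t-t')\partial^3}\partial_xF(t')\,dt'.\]
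By a solution we mean a real $u\in X$ with $u=e^{-t\partial^3}u_0-\D(u^4)$. By
Lemmas \ref{known} and \ref{quad} below such a function is continuous with
values in $H^s$, $s<-\frac16$, and lies in $L^4([0,t],L^\infty_x)$ for all
finite $t$. So it solves (\ref{eq}) in the sense of distributions.

We shall perturb a free wave which consists of three long wave packets, or
beams, at each of the frequency scales $\alpha^{-k}$, $k\ge0$. The beams of
one scale cross at one place. There they convert a signal of frequency
$\alpha^{-k}$ into a stronger one of frequency $\alpha^{1-k}$, which travels
on to the next crossing. Each of the five waves involved is spread out from a
focal point. The focal points of the beams have to lie in the past, so that
the beams disperse before their self-interaction matters. The first lemma
supplies suitable frequencies $p_j$ and curvatures $\kappa_j$.

Given $p_1,p_2,p_3>0$, a \emph{triple} is an element $q$ of
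$\{\pm p_1,\pm p_2,\pm p_3\}^3$. It is \emph{trivial} if two of its entries
are opposite. A \emph{resonant pair} for $q$ is a real pair $(\xi,\xi')$ with
$\xi+\xi'=\sum q_i$ and $\xi^3+\xi'^3=\sum q_i^3$, that is
\begin{equation}\label{pair}
\xi+\xi'=S:=q_1+q_2+q_3,\qquad S\xi\xi'=(q_1+q_2)(q_2+q_3)(q_3+q_1).
\end{equation}
For a trivial triple this means $\{\xi,\xi'\}=\{S,0\}$. Let $\mathcal R$ be
the set of all moduli $|\xi|,|\xi'|$ arising from nontrivial triples.

\begin{lemma}\label{numbers}
For every sufficiently small dyadic $\alpha$ there are
\[p_1=1+\tfrac95\alpha+O(\alpha^2),\quad p_2=\tfrac32,\quad
p_3=\tfrac32+\tfrac45\alpha+O(\alpha^2),\quad p_4=1,\quad p_5=\alpha,\]
as well as $\kappa_1,\kappa_2,\kappa_3\in(0,1)$ and $\kappa_4,\kappa_5\ne0$,
such that the following holds with $\varepsilon=(1,1,-1,-1,-1)$.
\begin{itemize}
\item[i)] $\sum\varepsilon_jp_j=\sum\varepsilon_jp_j^3=0$,
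$\ \sum\varepsilon_j\kappa_jp_j^m=0$ for $m=-1,1,3$, and
$1-\kappa_5^{-1}=\alpha^{-3}(1-\kappa_4^{-1})$.
\item[ii)] Every triple has $S\ne0$, and every resonant pair has
$\xi\neq\xi'$. The set $\mathcal R$ contains none of $0,p_1,p_2,p_3$. Its
elements $1$ and $\alpha$ arise only from the permutations of
$\pm(p_1,p_2,-p_3)$. If $\nu$ and $\alpha^k\nu$ lie in $\mathcal R$ with
$k\ge1$, then $\nu=k=1$.
\item[iii)] If $q_1,\dots,q_4\in\{\pm p_1,\pm p_2,\pm p_3\}$ do not form two
opposite pairs, then $\sum q_i\ne0$ and $(\sum q_i)^3\ne\sum q_i^3$.
\end{itemize}
\end{lemma}

Proof: The implicit function theorem determines $p_1$ and $p_3$ from the first
two equations in i). For the other four we try
\[\kappa_1=1+\alpha k_1,\quad\kappa_2=\tfrac34,\quad
\kappa_3=\tfrac34+\alpha k_3,\quad\kappa_4=1+\alpha k_4,\quad
\kappa_5=\alpha^2k_5.\]
Divide the equations for $m=1,3,-1$ by $\alpha$ and multiply the last one by
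$\alpha^2$. They become smooth up to $\alpha=0$, where they read
\begin{align*}
k_1-k_4-\tfrac32k_3&=-\tfrac65,&k_1-k_4-\tfrac{27}8k_3&=-\tfrac{27}{20},\\
k_1-k_4-\tfrac23k_3-k_5&=\tfrac{23}{15},&k_4&=-1/k_5.
\end{align*}
The solution $(k_1,k_3,k_4,k_5)=(-\frac{141}{200},\frac2{25},\frac38,-\frac83)$
is nondegenerate, so it persists for small $\alpha$. Since $k_1<0$ we have
$\kappa_1<1$.

Next we solve (\ref{pair}) for the nontrivial triples, up to order and a
common sign. The discriminant is negative, already at $\alpha=0$, if all
entries are positive, and for $(p_1,p_1,-p_2)$ and $(p_1,p_1,-p_3)$. The
remaining cases are
\[\begin{array}{l|l|l}
q&\xi&\xi'\\ \hline
(p_1,p_2,-p_3)&1&\alpha\\
(p_1,p_3,-p_2)&1+\frac{18}5\alpha+O(\alpha^2)&
-\alpha+\frac{162}{25}\alpha^2+O(\alpha^3)\\
(p_2,p_2,-p_3)&\frac32-\frac45\alpha+O(\alpha^2)&\frac{64}{75}\alpha^2+O(\alpha^3)\\
(p_3,p_3,-p_2)&\frac32+\frac85\alpha+O(\alpha^2)&\frac{64}{75}\alpha^2+O(\alpha^3)\\
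(p_i,p_j,-p_1),\ i,j\in\{2,3\}&1+\sqrt{5/8}+O(\alpha)&1-\sqrt{5/8}+O(\alpha).
\end{array}\]
(For the second line, divide its equation (\ref{pair}) by that of the first.)
Now ii) can be read off. If $(\sum q_i)^3=\sum q_i^3$ for a quadruple, then
$(\sum q_i,-q_4)$ is a resonant pair for $(q_1,q_2,q_3)$. By ii) this triple
is trivial, and so $\sum q_i=0$. Finally, $\sum q_i=0$ forces two opposite
pairs, because $3p_1>p_3$ and $2p_2\ne p_1+p_3$.
$\hfill\Box$

\vspace{0.3cm}

We fix such an $\alpha$ and a small absolute constant $\delta>0$. The large
parameter is the length $\Lambda$ of the beams, and
\[\beta=\Lambda^{-\frac12-\delta},\qquad
\sigma=\Lambda^{-\frac12-\frac\delta2},\qquad
T=\Lambda/\beta=\Lambda^{\frac32+\delta}.\]
Implicit constants never depend on $\Lambda$, and $o(1)$ refers to
$\Lambda\to\infty$. We write $A\lessapprox A'$ for
$A\lesssim\Lambda^{C\delta}A'$ with an absolute constant $C$.

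The crossing takes place at $(T,x_*)$, where $x_*=-3T(1+\alpha+\alpha^2)$. The
five rays through this point are given by $y_j=0$, and the focal points
$(t_j,x_j)$ lie on them:
\[y_j=x-x_*+3p_j^2(t-T),\qquad t_j=T(1-\kappa_j^{-1}),\qquad
x_j=x_*+3p_j^2(T-t_j).\]
By Lemma \ref{numbers} and the choice of $x_*$,
\begin{equation}\label{foci}
t_1,t_2,t_3\le-2cT,\qquad(t_5,x_5)=(\alpha^{-3}t_4,\alpha^{-1}x_4)
\end{equation}
for some $c>0$. For $H\in L^2(\R)$ let
\[E_jH(t,x)=(2\pi\beta p_j)^{-\frac12}\int
H\Big(\frac{\xi-p_j}{\beta p_j}\Big)e^{i(\xi(x-x_j)+\xi^3(t-t_j))}d\xi,\]
a free wave with the same $L^2$-norm as $H$. Substitute $\xi=p_j(1+\beta\eta)$
and note that $\beta^2\Lambda=\beta^3T\to0$, whereas $\beta^2T\to\infty$. For
$H\in C_0^\infty$ and $|t-T|\lesssim\Lambda$, stationary phase then gives
\begin{equation}\label{far}
\begin{split}
E_jH&=c_j\Lambda^{-\frac12}e^{i\phi_j}
\Big(H\Big(-\frac{\kappa_jy_j}{6p_j^2\Lambda}\Big)+o(1)\Big),\\
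\phi_j&=p_j(x-x_*)+p_j^3(t-T)-\frac{\kappa_jy_j^2}{12p_jT}.
\end{split}
\end{equation}
Here $|c_j|^2=|\kappa_j|/(6p_j^2)$, and the error tends to zero in
$L^2\cap L^\infty$ as a function of $y_j/\Lambda$. Expanding the squares and
using part i) of the lemma, we find that the phases match identically:
\begin{equation}\label{match}
\phi_1+\phi_2-\phi_3=\phi_4+\phi_5.
\end{equation}

The beams are $w_j=\Lambda^{1/6}E_jH_j$, $j=1,2,3$, with profiles
$0\le H_j\in C_0^\infty$ to be chosen independently of $\Lambda$. We call a
function \emph{negligible} where it is $O((T+|t|+|x|)^{-N})$ for every $N$.
Let $\rho=1+|t|/T$. For $t\ge-cT$ we have $t-t_j\sim\rho T$ by (\ref{foci}).
So van der Corput's lemma and integration by parts show for these $t$ that
\begin{equation}\label{beam}
\n{w_j(t)}{L^2}\lesssim\Lambda^{\frac16},\quad
|w_j|\lesssim\Lambda^{-\frac13}\rho^{-\frac12},\quad
w_j\mbox{ is negligible for }|y_j|\gg\Lambda\rho.
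\end{equation}
In particular a product of two different beams is negligible outside an
interval $J=[T-C\Lambda,T+C\Lambda]$. A superscript $k$ will denote the
rescaled copy
\[u^k(t,x)=\alpha^{-2k/3}u^0(\alpha^{-3k}t,\alpha^{-k}x),\]
which we refer to as stage $k$. We put
$W^0=\sum_{j=1}^3(w_j+\overline{w_j})$ and $W=\sum_{k\ge0}W^k$, so that
$\n{W}{X}\lesssim\Lambda^{1/6}$.

For a triple $q$ let $w_q$ be the corresponding product of three beams, a
negative entry standing for a conjugate factor. Let $\Pi_\xi$ be the Fourier
projection onto the \emph{window} $[\xi-\sigma|\xi|,\xi+\sigma|\xi|]$. The
resonant part of the linearization $-4\D((W^0)^3r)$ is
\[L^0r=-4\sum_q\sum_{(\xi,\xi')}\D\big(1_J(t)\,\Pi_\xi(w_q\Pi_{-\xi'}r)\big),\]
summed over the nontrivial triples and their ordered resonant pairs. Let $L^k$
be its rescaled copy, which acts during $J_k=\alpha^{3k}J$, and let
$L=\sum_{k\ge0}L^k$. Our main tool says that $r=Lr$ has nonzero solutions,
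although $L$ is a Volterra operator.

\begin{lemma}\label{amp}
The profiles $H_1,H_2,H_3$ can be chosen so that, for all large $\Lambda$, the
operator $I-L$ on the real valued functions in $Y$ has a two-dimensional
kernel and a right inverse $\mathcal S$ with $\|\mathcal S\|\lesssim1$.
\end{lemma}

Proof: \emph{Reduction to a recursion.} To solve $r-Lr=F$ we put $h=r-F$, so
that $h=L(h+F)$. The spectrum of $h$ lies in the windows around
$\pm\alpha^{-k}\mathcal R$, $k\ge0$, and $h$ is a free wave between the
intervals $J_k$. On $J_k$, after rescaling, it solves a linear differential
equation in $L^2$. The perturbation of the Airy flow in this equation has
operator norm $O(\Lambda^{-1})$ by (\ref{beam}), and it lasts for a time
$O(\Lambda)$. So Gronwall's inequality applies with a uniform constant.

For large $\Lambda$ two windows are equal or disjoint. By Lemma
\ref{numbers} ii), only those around $\pm\alpha^{-k}$ belong to two stages,
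namely to $k+1$ and $k$, and they are coupled only among themselves. In all
other windows $h$ starts from zero at the beginning of the relevant $J_k$, and
is thus determined and bounded by $F$.

In the window around $\alpha^{-k}$, between $J_{k+1}$ and $J_k$, we write $h$
as the stage $k$ copy of $E_4h_k$, with $h_k\in L^2$. (For $k=-1$ this refers
to all times after $J_0$.) In the window around $\alpha^{1-k}$ the function
$h$ vanishes before $J_k$. Hence the equation is equivalent to
\begin{equation}\label{rec}
h_{k-1}=\T_\Lambda h_k+f_k\quad(k\ge0),\qquad\n{f_k}{L^2}\lesssim\n{F}{Y},
\end{equation}
where $f_k$ depends linearly on $F$ and the real linear operator $\T_\Lambda$
does not depend on $k$. We let $\T_\Lambda$ begin with the projection onto the
window, so that it acts on all of $L^2$. Every bounded solution of (\ref{rec})
gives $h\in Y$ with $\n{h}{Y}\lesssim\sup_k\n{h_k}{L^2}+\n{F}{Y}$. Indeed, the
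$U^2$-norm of a Duhamel integral is controlled by the $L^1_tL^2_x$-norm of its
source, and $h_\mu$ vanishes for $t\mu^3\le1$.

\emph{The limit operator.} Let $\tau=(t-T)/\Lambda$, $\zeta=(x-x_*)/\Lambda$
and $\eta_j=-\kappa_j(\zeta+3p_j^2\tau)/(6p_j^2)$. With
$G=24\prod_{j=1}^3|c_j|H_j(\eta_j)$ we consider
\begin{equation}\label{model}
(\partial_\tau-3\partial_\zeta)a=Gb,\qquad
(\partial_\tau-3\alpha^2\partial_\zeta)b=\alpha Ga.
\end{equation}
If $a=|c_4|H(\eta_4)$ and $b=0$ at $\tau=-\infty$, then
$b=|c_5|\tilde H(\eta_5)$ at $\tau=+\infty$ for some $\tilde H$. We define
$\T H=\alpha^{-1/6}\tilde H$ and claim that, in operator norm and for some
real $\theta=\theta(\Lambda)$,
\begin{equation}\label{conv}
\T_\Lambda H=e^{i\theta}\,\T\overline H+o(1)H.
\end{equation}

To see this, take $F=0$ and write $\Pi_1h=\Lambda^{-1/2}e^{i\phi_4}a$ and
$\Pi_\alpha h=\Lambda^{-1/2}e^{i(\phi_5+\theta')}\overline b$ on $J$. In the
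two windows we replace $\xi^3$ by its tangent line and $\partial_x$ in the
source by $ip_j$. We also replace $w_1w_2\overline{w_3}$ by the main term from
(\ref{far}). Since $\sigma^2\Lambda\to0$, this changes the solution operator
by $o(1)$. The triple $(p_1,p_2,-p_3)$ has six orderings. So by (\ref{match}),
and for a suitable constant $\theta'$, we arrive at (\ref{model}), except that
there are orthogonal projections in front of the right hand sides. These are
the window projections conjugated with the phases. They commute with the
transport, and they converge strongly to the identity, because
$\partial_x\phi_j-p_j=O(\beta)=o(\sigma)$ for bounded $\zeta$.

The first Picard iterate, which maps the incoming $a$ to the integral of $Ga$
along the characteristics of $b$, is compact from $L^2$ to
$C_\tau(L^2_\zeta)$: its Hilbert-Schmidt kernel depends continuously on
$\tau$. The operations following it are uniformly bounded and converge
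strongly. The one preceding it is the passage from $H$ to $a$. By (\ref{far})
this is, up to a constant phase, a projection composed with a unitary map
which converges strongly to a unitary map, so its adjoint converges strongly
as well. Therefore the composition converges in norm. Lastly, (\ref{foci})
shows that $E_5\tilde H$ is exactly the stage $-1$ copy of
$E_4(\alpha^{-1/6}\tilde H)$. This proves (\ref{conv}).

\emph{Choice of the profiles.} The operator $\T$ is defined for every
$G\in L^1_\tau L^\infty_\zeta$ and depends continuously on it. Take first
$H_j(\eta)=ge^{-\eta^2}$ with $g>0$. The Picard series shows that $\T$ is a
Hilbert-Schmidt operator with a strictly positive kernel, and that this kernel
divided by $g^3$ is nondecreasing in $g$. By Jentzsch's theorem
\cite[V.6.6]{S74}, the spectral radius of such an operator is positive, is an
algebraically simple eigenvalue, and exceeds the modulus of all other points
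of the spectrum. Here the radius is continuous and strictly increasing in $g$,
and runs from $0$ to $\infty$. Choose $g$ slightly above the value at which it
equals $1$. Then $\T$ has one simple eigenvalue larger than $1$, and the rest
of its spectrum lies in the open unit disc. This persists if we cut off the
Gaussians far enough out, which fixes the $H_j$.

Up to the rotation $H\mapsto e^{i\theta/2}H$, the main term of (\ref{conv})
acts as $\T$ on real parts and as $-\T$ on imaginary parts. So for large
$\Lambda$ we have an invariant splitting $L^2=\mathcal E_s\oplus\mathcal E_u$
with $\dim_\R\mathcal E_u=2$, such that the powers of $\T_\Lambda$ on
$\mathcal E_s$ and those of $\T_\Lambda^{-1}$ on $\mathcal E_u$ decay
exponentially. All constants are uniform in $\Lambda$. The bounded solutions
of (\ref{rec}) are then
\[h_k=\T_\Lambda^{-k-1}e+\sum_{j>k}\T_\Lambda^{j-k-1}f_j^{(s)}
-\sum_{0\le j\le k}\T_\Lambda^{j-k-1}f_j^{(u)},\qquad e\in\mathcal E_u,\]
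and both assertions follow.
$\hfill\Box$

\vspace{0.3cm}

It remains to show that all other interactions are small, although $W$ is
large. We first collect the standard estimates which are needed. Let $Q_{<M}$
be a smooth Fourier cutoff to the points within distance $M$, in the time
frequency, of the cubic curve of the Airy equation, and let
$Q_{\ge M}=I-Q_{<M}$.

\begin{lemma}\label{known}
\begin{itemize}
\item[i)] If $u$ has frequencies $|\xi|\sim\mu$, then
\[\n{u}{L^\infty_tL^2_x}+\mu^{\frac16}\n{u}{L^6}
+\mu^{\frac14}\n{u}{L^4_tL^\infty_x}+\n{u}{L^8}
\lesssim\n{u}{V^2}\lesssim\n{u}{U^2}.\]
\item[ii)] Let $\Pi$ be a Fourier projection in $x$. If
$|\xi_1^2-\xi_2^2|\ge\nu$ for all frequencies of $u$ and $v$ contributing to
$\Pi(uv)$, then $\n{\Pi(uv)}{L^2}\lesssim\nu^{-1/2}\n{u}{U^2}\n{v}{U^2}$.
\item[iii)] $Q_{<M}$ and multiplication by indicator functions of time
intervals are uniformly bounded on $U^2$ and $V^2$, and
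$\n{Q_{\ge M}u}{L^2}\lesssim M^{-1/2}\n{u}{V^2}$.
\item[iv)] $\n{1_{[0,t)}(\D F)_\mu}{U^2}\lesssim\mu\sup|\iint F\varphi|$, the
supremum being taken over $\varphi$ supported in $[0,t)\times\R$ with
frequencies $\sim\mu$ and $\n{\varphi}{V^2}\le1$.
\end{itemize}
\end{lemma}

Quotation/proof: For free waves, i) is in \cite{KPV91}, and ii) follows from
the computation proving Gr\"unrock's bilinear estimate \cite[Lemma 1]{G05}.
Estimates for free waves with time exponent $p$ carry over to $U^p$, and
$V^2\subset U^p$ for $p>2$. For these two facts and for iii) and iv) see
\cite[Section 2]{HHK}.
$\hfill\Box$

\vspace{0.3cm}

The next lemma is a variant of the quadrilinear estimates in
\cite{G05,T07,KM12}. We include the proof, which follows Gr\"unrock's
division into cases, because it will have to be refined. Let $u_1,\dots,u_4$
have frequencies $\sim\mu_1,\dots,\mu_4$, with maximum $\mu^*$ and minimum
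$\mu_*$. Let $\varphi$ be a test function as in iv) of frequency
$\mu_0\lesssim\mu^*$, and put
$\mathcal I=\mu_0^{5/6}|\iint u_1u_2u_3u_4\varphi|$.

\begin{lemma}\label{quad}
We have
\begin{equation}\label{dyadic}
\mathcal I\lesssim\min(1,t\mu^{*3})
\Big(\frac{\mu_0}{\mu^*}\Big)^{\frac13}\Big(\frac{\mu_*}{\mu^*}\Big)^{\frac16}
\prod_{i=1}^4\mu_i^{-\frac16}\n{u_i}{U^2}.
\end{equation}
Consequently $\n{\D(u_1u_2u_3u_4)}{Y}\lesssim\prod\n{u_i}{X}$ for arbitrary
$u_i\in X$.
\end{lemma}

Proof: By scaling let $\mu^*=1$. For $t\le1$, (\ref{dyadic}) follows from
H\"older's and Bernstein's inequalities. For $t\geq 1$ we cut the inputs into
boundedly many pieces with short intervals as spectra. There are three cases.

A) The moduli of the frequencies of two inputs differ by $\gtrsim1$. If
$\mu_*\ll1$ we take the lowest and the highest input for this pair. We apply
Lemma \ref{known} ii) to the pair and put the other three functions in $L^6$.
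This gives the factor $\mu_0^{2/3}\mu_*^{1/6}$.

B) All four moduli are nearly equal, $u_1,u_2$ have positive and $u_3,u_4$
negative frequencies. One of the products $u_1u_3$, $u_2u_4$ must have
frequency $\gtrsim\mu_0$, and there ii) applies with $\nu\sim\mu_0$. The other
product is placed in $L^2_tL^\infty_x$ and $\varphi$ in $L^\infty_tL^2_x$,
which gives $\mu_0^{1/3}$.

C) All four moduli are nearly equal and at least three signs agree. Then
$|(\sum\xi_i)^3-\sum\xi_i^3|\gtrsim1$, so one of the five functions carries
$Q_{\ge M}$ with $M\sim1$. We put it in $L^2$ and the others in $L^8$.

Finally, $\omega(t\mu^{*3})\lesssim(\mu^*/\mu_0)^{1/4}\omega(t\mu_0^3)$. After
division by $\omega(t\mu_0^3)$, the factor in (\ref{dyadic}) is therefore at
most
\begin{equation}\label{decay}
\min(1,t\mu^{*3})^{\frac{11}{12}}(\mu_0/\mu^*)^{\frac1{12}}(\mu_*/\mu^*)^{\frac16},
\end{equation}
and this is summable over $\mu_1,\dots,\mu_4$.
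$\hfill\Box$

\vspace{0.3cm}

We now add the bound harmonics to $W$. Let $N^0$ be what is left of $(W^0)^4$
after the terms $|w_i|^2|w_j|^2$ are removed. To each product in $N^0$ we
apply the quadrilinear Fourier multiplier
$\sum\xi_i/((\sum\xi_i)^3-\sum\xi_i^3)$, and we call the sum $Z^0$. Then
$(\partial_t+\partial_x^3)Z^0=-\partial_xN^0$. By Lemma \ref{numbers} iii),
$Z^0$ has frequencies $\sim1$ and the multiplier is smooth near the relevant
points. So $Z^0$ is a superposition, with a fixed Schwartz kernel, of products
of four translated beams, and for $t\ge0$
\begin{equation}\label{Z}
|Z^0|\lesssim\Lambda^{-\frac43}\rho^{-2},\qquad
\n{Z^0(t)}{L^2}\lesssim\Lambda^{-\frac56}\rho^{-\frac32}.
\end{equation}
With $Z=\sum_{k\ge0}Z^k$ and $N=\sum_{k\ge0}N^k$, our approximate solution is
\[U=W+Z=e^{-t\partial^3}U(0)-\D N.\]

\begin{lemma}\label{small}
The following estimates hold:
\begin{itemize}
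\item[i)] $\n{Z}{X}\lessapprox\Lambda^{-1/12}$,
\item[ii)] $\n{\D(U^4-N)}{Y}\lessapprox\Lambda^{-7/24}$,
\item[iii)] $\n{4\D(U^3r)+Lr}{Y}\lessapprox\Lambda^{-1/24}\n{r}{Y}$,
\item[iv)] $\n{\D(U^2rr')}{Y}\lessapprox\Lambda^{1/4}\n{r}{Y}\n{r'}{Y}$.
\end{itemize}
\end{lemma}

Proof: Let $w$ denote any of the beams or their conjugates. On $t\ge0$,
(\ref{beam}) gives
\begin{equation}\label{Lq}
\n{w}{L^p}^p\lesssim\Lambda^{1-\frac p3}T\quad(p>4),\qquad
\n{w}{L^6}\lessapprox\Lambda^{\frac1{12}},\qquad
\n{w}{L^4_tL^\infty_x}\lessapprox\Lambda^{\frac1{24}}.
\end{equation}
Let $(\chi_n)_{n\ge0}$ be a smooth dyadic partition of unity on $[0,\infty)$,
with $\chi_0$ supported in $[-cT,2T]$ and $\chi_n$ in $[2^{n-1}T,2^{n+1}T]$.
We shall only use modulations $M\gtrsim\Lambda^{-1}$. The part of $\chi_n$
with time frequencies $\gtrsim M$ is $O((2^nTM)^{-j})$ for every $j$, with
rapid decay in $t/(2^nT)$, and $TM\gtrsim\Lambda^{1/2}$. We discard it, so that
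the cutoffs do not affect the resonance relations.

i) The space-time spectrum of $N^0$ has distance $\gtrsim1$ from the cubic
curve. By Lemma \ref{known} iii), iv) and (\ref{beam}),
\[\n{Z^0}{U^2}\lesssim\n{Z^0(0)}{L^2}+\sum_n\n{\chi_nN^0}{L^2}
\lesssim\Lambda^{-\frac56}T^{\frac12}\lessapprox\Lambda^{-\frac1{12}}.\]

For ii) -- iv) we make two reductions. Since $\n{U}{X}\lesssim\Lambda^{1/6}$,
(\ref{decay}) shows that the dyadic configurations in which two of the five
frequencies have a ratio above $\Lambda^{100}$ contribute $O(\Lambda^{-1})$
altogether. For fixed $\mu_0$ only $O(\log^4\Lambda)$ configurations remain,
and it suffices to estimate each of them.

Next, different stages do not meet. The rays $y_j=0$, $j\le3$, start at
$x=3T(p_j^2-1-\alpha-\alpha^2)\in(7\alpha T,4T)$. So they run inside the wedge
\[\{t\ge0,\quad6\alpha T-3t/\alpha<x<6T-3\alpha t\}\]
at a distance $\gtrsim T+t$ from its sides, and $U^0=W^0+Z^0$ is negligible
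outside this wedge. The rescaled wedges are pairwise disjoint. Hence in a
remaining configuration any product containing two different stages is
negligible. By scaling we may thus replace $U$ by $U^0$.

If $\mu_0\lesssim1$, then
$\mu_0^{5/6}/\omega(t\mu_0^3)\lesssim\mu_0^{7/12}/\omega(t)$. So a source $F$
contributes to the $Y$-norm at most a constant times
\begin{equation}\label{energy}
\mu_0^{\frac7{12}}\big(\n{F}{L^1_tL^2_x}+\n{F}{L^\infty_tL^2_x}\big).
\end{equation}

ii) For the terms containing $Z^0$, (\ref{Z}) and (\ref{energy}) give
$\Lambda^{\frac16-2}T\lessapprox\Lambda^{-1/3}$. There remains
$|w_i|^2|w_j|^2$. Integration by parts shows that the Fourier transform of
$|w(t)|^2$ at $\xi$ decays faster than any power of $|\xi|\Lambda\rho$. So we
may assume $\mu_0\lesssim\Lambda^{-1+\delta}$. Let $p=2+\delta$. For free
waves the bilinear estimate and Bernstein's inequality give a bound in $L^p$.
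It carries over to $V^2$, so that $\n{w\varphi}{L^p}\lesssim\Lambda^{1/6}$.
The other three beams are placed in $L^{3p'}([0,t]\times\R)$, where
$3p'=6-O(\delta)$. By (\ref{beam}) and (\ref{Lq}) the contribution is
\[\lessapprox\frac{\mu_0^{5/6}}{\omega(t\mu_0^3)}\,
\Lambda^{\frac16+\frac14}\min(1,t/T)^{\frac12}
\lesssim\mu_0^{\frac7{12}}T^{-\frac1{12}}\Lambda^{\frac5{12}}
\lessapprox\Lambda^{-\frac7{24}}.\]

iii) Let $\n{r}{Y}=1$ and consider the piece $r_\mu$. Either
$\mu\sim\mu_0\gg1$ or $\max(\mu,\mu_0)\sim1$. We begin with the terms
containing $Z^0$. If $\mu\lesssim1$, (\ref{energy}) gives
$\Lambda^{-2}T\lessapprox\Lambda^{-1/2}$. If $\mu\gg1$, we keep $Z^0$ and one
more factor in $L^2_tL^\infty_x$ and apply the bilinear estimate to the third
factor and $r_\mu$. This gives
$\Lambda^{\frac16-\frac53}T^{\frac12}\lessapprox\Lambda^{-3/4}$.

Now consider $w_qr_\mu$ for a triple $q$. If $\xi_1,\xi_2,\xi_3$ are the
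frequencies of the beams, $-\xi'$ that of $r$ and $\xi$ that of the output,
then $\xi_i=q_i+O(\beta)$, $\xi+\xi'=\sum\xi_i$, and
\[\Omega:=\xi^3+\xi'^3-\sum\xi_i^3
=3(\xi_1+\xi_2)(\xi_2+\xi_3)(\xi_3+\xi_1)-3(\xi+\xi')\xi\xi'.\]
If $|\Omega|\gtrsim M$, then $r_\mu$ or $\varphi$ has modulation $\gtrsim M$.
So Lemma \ref{known} iii) bounds the contribution of $\chi_nw_qr_\mu$ by
\begin{equation}\label{mod}
\mu_0^{\frac56}\mu^{\frac16}M^{-\frac12}\n{\chi_nw_q}{L^2_tL^\infty_x}\,\omega_n,
\qquad
\omega_n=\sup_t\frac{\omega(\min(t,2^{n+1}T)\mu^3)}{\omega(t\mu_0^3)}.
\end{equation}
Here $\omega_n\lesssim1$ if $\mu\sim\mu_0$, $\ \omega_n\lesssim\mu_0^{-1/4}$ if
$\mu_0\ll1$, and $\omega_n\lesssim\min(1,(2^nT)^{1/12}\mu^{1/4})$ if $\mu\ll1$.
Moreover $\n{\chi_nw_q}{L^2_tL^\infty_x}\lessapprox2^{-n}\Lambda^{-1/4}$. For
$\mu\gg1$ we have $|\Omega|\gtrsim\mu^2$, and (\ref{mod}) sums to
$\lessapprox\Lambda^{-1/4}$. So let $\mu\lesssim1$ and $m=\min(\mu,\mu_0)$.

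Suppose first that all three factors come from the same beam. Then the first
term of $\Omega$ is $O(\beta^2)$, unless all signs agree. In that case, say
with $q_i=p_j$, we have $\Omega\approx24p_j^3-9p_j\xi\xi'\gtrsim1$, because
$4\xi\xi'\le(\xi+\xi')^2$. Hence $|\Omega|\gtrsim m$ for $m\ge\Lambda^{-1}$.
For such $m$ the sum of (\ref{mod}) over $n$ is $\lessapprox\Lambda^{-1/4}$ if
$\mu\sim1$, and if $\mu\ll1$ it is
\[\lessapprox\Lambda^{-\frac14}T^{\frac1{12}}\mu^{-\frac1{12}}
\lessapprox\Lambda^{-\frac1{24}}.\]
If $\mu_0\le\Lambda^{-1}$, then (\ref{energy}) gives
$\mu_0^{7/12}T/\Lambda\lessapprox\Lambda^{-1/12}$. If $\mu\le\Lambda^{-1}$, we
use the bilinear estimate for $wr_\mu$ together with
$\n{\chi_nw^2}{L^2_tL^\infty_x}\lessapprox2^{-n/2}\Lambda^{1/12}$ and obtain
\[\sum_n2^{-\frac n2}\Lambda^{\frac14}\mu^{\frac16}\omega_n
\lessapprox\Lambda^{\frac38}\mu^{\frac5{12}}\le\Lambda^{-\frac1{24}}.\]
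It is for these low frequency inputs that the weight $\omega$ was introduced.

Suppose next that $q$ involves two different beams. Then $w_q$ is negligible
outside $J$, so that $\n{w_q}{L^1_tL^\infty_x}\lesssim1$ and
$\sum_n\n{\chi_nw_q}{L^2_tL^\infty_x}\lesssim\Lambda^{-1/2}$. For
$m\le\Lambda^{-1/4}$, (\ref{energy}) gives
$\mu_0^{7/12}\mu^{1/6}\lesssim\Lambda^{-1/24}$. Let $m\ge\Lambda^{-1/4}$. Up
to $O(\beta)$, $\Omega$ is a quadratic polynomial in $\xi$ whose real zeros
are simple and correspond to the resonant pairs. The zeros belonging to a
trivial triple are excluded by $m\gg\sigma$. Hence $|\Omega|\gtrsim\sigma$,
unless $q$ is nontrivial and $\xi,\xi'$ both lie in the windows of one of its
resonant pairs. The latter terms make up $L^0r$, apart from a negligible
error. The others are
$\lesssim\sigma^{-1/2}\Lambda^{-1/2}\lessapprox\Lambda^{-1/4}$ by (\ref{mod}).

iv) The terms containing $Z$ are $\lessapprox\Lambda^{1/12}$ by i) and Lemma
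\ref{quad}. For two beams we go through the proof of that lemma again. The
factor $\omega(t\mu^{*3})$ is now supplied by $r\in Y$.

In case A the separated pair can be chosen to contain at most one beam: if the
two beams are separated from each other, a piece of $r$ is separated from one
of them. By (\ref{Lq}) the beams cost at most
$\Lambda^{\frac16+\frac1{12}}$. In case B we put the beams into different
products, at the cost $\Lambda^{\frac16+\frac1{24}}$. In case C we regard them
as free waves on all of $\R^2$. They have no high modulation part, and
\[\n{w}{L^8(\R^2)}\le\n{w}{L^6(\R^2)}^{3/4}\n{w}{L^\infty(\R^2)}^{1/4}
\lesssim\Lambda^{\frac16}\beta^{\frac18}\le\Lambda^{\frac18}.\]
In each case the total is $\lessapprox\Lambda^{1/4}$.
$\hfill\Box$

\vspace{0.3cm}

By Lemma \ref{quad} and the contraction principle there is $\epsilon_0>0$ such
that every datum with $\n{u_0}{B}\le\epsilon_0$ has exactly one solution with
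$\n{u-e^{-t\partial^3}u_0}{X}\le\epsilon_0$. We can now show that for large
data uniqueness fails in this very class.

\begin{satz}
For every $\epsilon>0$ there is a nonempty open set $\mathcal O$ of real data
in $\dot B^{-1/6}_{2,\infty}(\R)$ with the following property. For each
$u_0\in\mathcal O$ problem (\ref{eq}) has a family of solutions $u\in X$ on
$[0,\infty)$, continuously parametrized by a two-dimensional disc, such that
\[\n{u-e^{-t\partial^3}u_0}{X}\le\epsilon.\]
No two members of the family agree on an interval $[0,t_0]$ with $t_0>0$.
\end{satz}

Proof: Let $\Lambda$ be large and
$\mathcal O=\{U(0)+v:\n{v}{B}<\Lambda^{-1}\}$. With $z=e^{-t\partial^3}v$, the
function $u=U+z+r$ is a solution with datum $U(0)+v$ if and only if
\begin{equation}\label{fix}
r-Lr=\Phi(r):=-\D\big((U+z+r)^4-N\big)-Lr.
\end{equation}
We work in the ball $\n{r}{Y}\le R=\Lambda^{-13/48}$. By Lemma \ref{quad} the
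terms containing $z$ have size and Lipschitz constant $O(\Lambda^{-1/2})$
there. Lemma \ref{small} ii) gives
$\n{\Phi(0)}{Y}\lessapprox\Lambda^{-1/48}R$. By parts iii) and iv), and by
Lemma \ref{quad} for the cubic and quartic terms in $r$, the Lipschitz
constant of $\Phi$ is
\[\lessapprox\Lambda^{-\frac1{24}}+\Lambda^{\frac14}R+\Lambda^{\frac16}R^2
\lesssim\Lambda^{-\frac1{48}}.\]
As $\delta$ is small, both $\n{\Phi(0)}{Y}/R$ and this constant tend to zero.
So for each $h\in\ker(I-L)$ with $\n{h}{Y}\le R/2$ the map
$r\mapsto h+\mathcal S\Phi(r)$ is a contraction of the ball, by Lemma
\ref{amp}. Its fixed point solves (\ref{fix}) and depends continuously on $h$.
Different $h$ give different fixed points, since $h=r-\mathcal S\Phi(r)$.
Furthermore
\[\n{u-e^{-t\partial^3}u_0}{X}\lesssim\n{Z}{X}+R\lessapprox\Lambda^{-\frac1{12}},\]
which is below $\epsilon$ for large $\Lambda$.

Suppose that two of the fixed points agree on $[0,t_0]$, $t_0>0$. Only
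finitely many $J_k$ meet $[t_0,\infty)$. Hence $L$, restricted to functions on
a time interval of length $\ell$ in $[t_0,\infty)$, has norm at most
$C(t_0)\ell$. Since $L$ and $\Phi$ are causal and $\Phi$ has a small Lipschitz
constant, (\ref{fix}) shows that the two functions agree on $[0,t_0+\ell]$ for
some $\ell=\ell(t_0)>0$. Repeating this step, we see that they agree for all
times.
$\hfill\Box$

\begin{kor}
Let $s<-\frac16$. For a dense set of real $u_0\in H^s(\R)$ there is $t_0>0$
such that (\ref{eq}) has a continuum of distributional solutions in
$C([0,t_0],H^s)\cap L^4([0,t_0],L^\infty)$.
\end{kor}

Proof: Let $f$ be real with $\hat f\in C_0^\infty(\R\setminus\{0\})$. Such
functions are dense in $H^s$. Fix $\Lambda$ as above. For a small dyadic
$\lambda$ put $v=\lambda^{2/3}f(\lambda\,\cdot)$ and
$z=1_{[0,2T)}e^{-t\partial^3}v$. Then $\n{z}{X}$ is bounded independently of
$\lambda$. In every term containing $z$ we have $\mu_*\lesssim\lambda$, and
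the time integration ends at $2T$. So we can extract from (\ref{decay}) the
factor
\[(\mu_*/\mu^*)^{\frac1{12}}\min(1,T\mu^{*3})^{\frac1{36}}
\lesssim(\lambda^3T)^{\frac1{36}}\]
and still sum. For small $\lambda$ these terms are therefore as small as in
the proof of the theorem, and that proof yields a continuum of solutions on
$[0,T]$ with datum $U(0)+v$. Scaling back we obtain the datum
$f+\lambda^{-2/3}U(0,\cdot/\lambda)$. Its second term has a fixed norm in $B$
and frequencies $\gtrsim1/\lambda$, so it tends to zero in $H^s$ as
$\lambda\to0$.
$\hfill\Box$

\vspace{0.3cm}

\emph{Remark}: The data in $\mathcal O$ do not belong to $H^{-1/6}$, since all
stages of $U(0)$ have the same critical norm. Whether the unique local
solutions with large data in $\dot H^{-1/6}$ are global is a different
question, which is not decided here.

\end{document}
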